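\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}
\renewcommand{\a}{\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\fa}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vs}{\varsigma}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bb}{\mathbf b}
\newcommand{\sd}{\mathsf d}
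\newcommand{\bd}{\bar{\mathsf d}}
\newcommand{\sw}{\mathsf w}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\llan}{\langle\!\langle}
\newcommand{\rran}{\rangle\!\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Glauber+Zero-range interfaces at fast reaction rates]
{Mean curvature flow and its corrections from\\ Glauber+Zero-range particles at fast reaction rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Zero-range process on a torus of side $N$, speeded up by $N^2$, together with a balanced bistable Glauber dynamics speeded up by $K$. El Kettani, Funaki, Hilhorst, Park and Sethuraman derived motion by mean curvature when $K$ is at most a small power of $\log N$. We determine the interface motion in dimensions $d\ge3$ for all $1\ll K\le N^2/(\log N)^C$. The interface is carried by a uniform drift of order $K/N$. In the frame of this drift, it moves by mean curvature if $K\ll N^{4/3}$. At $K\asymp N^{4/3}$ a further normal velocity appears, given by a Green--Kubo formula, and for larger $K$ this velocity dominates. In $d=2$ we obtain mean curvature flow for $K\le N^{4/3}/(\log N)^C$. The system starts near local equilibrium. The limits hold past singularities, and neither a spectral gap nor attractiveness is assumed.
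\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a Glauber+Zero-range process on $\T^d_N=(\Z/N\Z)^d$, particles jump at rates of order $N^2$, and are created and annihilated at rates of order $K$. When the reaction favors two densities equally and $K\to\infty$, the torus splits into two phases. El Kettani, Funaki, Hilhorst, Park and Sethuraman \cite{EFHPS} proved that the boundary between the phases moves by mean curvature, as long as this flow is smooth, provided $K\le\de(\log N)^{\sigma/2}$ for some $\sigma\in(0,1)$. The transition layer is $N/\sqrt K$ sites wide, so the question of its motion makes sense for all $K\ll N^2$. We answer it in $d\ge3$, up to a logarithmic factor at the end of this range.

\subsection{Motion by mean curvature and the Allen--Cahn equation}

For fixed $K$, the hydrodynamic equation is
\begin{equation}\label{AC}
\partial_tu=\Delta\fa(u)+Kf(u).
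\end{equation}
As $K\to\infty$, its solutions develop an interface with normal velocity $\la_0\kappa$, where $\kappa$ is the sum of the principal curvatures and $\la_0$ depends on $\fa$ and $f$; see \cite{EFHPS2}. Write
$$R=\sqrt K,\qquad L=N/\sqrt K .$$
A perturbation of $f$ of size $\e$ changes the velocity by an amount of order $R\e$. Hence corrections to \eqref{AC} of relative order $L^{-1}$ become visible when $K\asymp N$. Those of order $L^{-2}$ become visible when $K\asymp N^{4/3}$.

\subsection{Scaling limits of the particle system and main result}

Both corrections are present. The first comes from the asymmetry of the Glauber rates, and it only translates the interface. The second comes partly from the range of the rates, and partly from the correlations that the dynamics builds between nearby sites. Informally, Theorem \ref{main} says that in $d\ge3$ the dense phase advances with velocity
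\begin{equation}\label{law}
\la_0\kappa+\frac{K^{3/2}}{N^2}\,\mathsf c(n)\qquad\text{in a frame moving with velocity }\frac KN\,\bb_* .
\end{equation}
Here $n$ is the unit normal pointing into the dense phase, $\kappa=\dv n$, $\bb_*$ is a vector, and $\mathsf c$ is a quadratic form. In particular, the conclusion of \cite{EFHPS} holds for all $K=o(N)$ in every $d\ge2$. In the moving frame it holds for all $K=o(N^{4/3})$ in $d\ge3$. Example \ref{example} shows that both ranges are optimal.

There are two limitations. In $d=2$ we stop at $K=N^{4/3}/(\log N)^C$, and we neither locate the exact threshold nor prove that one exists. Also, the initial relative entropy with respect to local equilibrium may be at most a small power of $N$, whereas \cite{EFHPS} allows $O(N^{d-\e})$ for logarithmic $K$.

\subsection{Probabilistic vs PDE arguments}

The logarithmic restriction in \cite{EFHPS} comes from Gronwall's inequality for the entropy relative to one deterministic profile. We use instead a random profile, corrected at time intervals $1/K$ according to the observed configuration. We estimate the entropy only in boxes smaller than the layer. There the Dirichlet form controls the entropy, and nothing grows exponentially. The outcome is Theorem \ref{thmA}: the particle density follows a corrected Allen--Cahn equation with a small random force.

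In low dimensions this force is too large for sub and super solutions, although its conditional mean is small. The PDE part, Theorem \ref{thmB}, therefore replaces the comparison argument by a weighted integral of the solution which is almost a supermartingale.

\subsection{Comparison to previous works}

For Glauber+Kawasaki dynamics with simple exclusion, Bonaventura \cite{B} and Katsoulakis and Souganidis \cite{KS} reached a small power of $N$ by means of correlation functions. The result of \cite{KS} holds past singularities. Entropy methods were used in \cite{FT} and, for nonlinear diffusions, in \cite{EFHPS,FMST,F}. The largest range in these works is $K\le\de\log N$. Corrections of order $L^{-2}$ under rapid stirring are known for the critical value of the contact process \cite{Ko,BM}. Sharp interface limits for a stochastic version of \eqref{AC} are studied in \cite{XZ}.

Several tools below are adapted from earlier work. The relative entropy method is due to Yau \cite{Y}. Its localization to nested boxes follows the idea of Fritz \cite{Fr}; see also \cite{LY}. Our Boltzmann--Gibbs principle combines Stein's integration by parts with the flows of Jara and Menezes \cite{JM}. A different multiscale entropy estimate, for exclusion processes, is in \cite{LS}. Proposition \ref{LSI} is a two-scale logarithmic Sobolev inequality in the spirit of \cite{LuY,GOVW}. Lemma \ref{GK} is a version of Varadhan's description of closed forms \cite{V,KL}, in which transience takes the place of the spectral gap. In the PDE part, the completion of a square resembles that of \cite{FLS}, and the passage from smooth test surfaces to the level set flow follows Barles and Souganidis \cite{BS}.

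\subsection{Outline of the paper}

Section \ref{s2} states the results and deduces the main theorem from its probabilistic and PDE parts. Section \ref{s3} states the static estimates. The two parts are proved in Sections \ref{s4} and \ref{s5}, and the static estimates in Section \ref{s6}.

\section{Models and main results}\label{s2}

\subsection{Glauber+Zero-range processes}

Let $d\ge2$. For $\eta\in\Z_+^{\T_N^d}$, we write $\eta^{x,y}$ for the configuration with one particle moved from $x$ to $y$, and $\eta^{x,\pm}$ for that with one particle added or removed at $x$. Shifts are denoted by $\tau_x$. The process $\eta^N(t)$ has generator $N^2L_{ZR}+KL_G$, where
$$L_{ZR}F=\sum_x\sum_{y\sim x}g(\eta_x)\{F(\eta^{x,y})-F(\eta)\},\qquad
L_GF=\sum_{x,\pm}c_x^\pm(\eta)\{F(\eta^{x,\pm})-F(\eta)\}.$$
Here $g(0)=0<g(k)$ for $k\ge1$, and $c_x^\pm=\tau_xc^\pm$ for local functions $c^\pm$. We assume the following.
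\begin{itemize}
\item[(De)] $\fa^*:=\liminf g(k)>0$, and the mean of the law on $\Z_+$ proportional to $\fa^k/(g(1)\cdots g(k))$ diverges as $\fa\uparrow\fa^*$.
\item[(LG)] $g(k)\le Ck$.
\item[(BR)] $0\le c^+\le C$ and $0\le c^-\le Cg(\eta_0)$.
\end{itemize}
Let $\fa(\rho)$ be the parameter for which the law in (De) has mean $\rho$. We denote this law, and its products, by $\nu_\rho$. Its variance is $\fa/\fa'$. Put $f(\rho)=E_{\nu_\rho}[c^+-c^-]$.
\begin{itemize}
\item[(BS)] $f$ has exactly three positive zeros $\a_-<\a_*<\a_+$, with $f'(\a_\pm)<0<f'(\a_*)$, and $\int_{\a_-}^{\a_+}f\fa'=0$.
\end{itemize}
These conditions follow from those of \cite{EFHPS}. The spectral gap condition (SP) of that paper, and the product form of $c^\pm$, are not needed.

We now define the coefficients in \eqref{law}. Integrals in the density variable without limits are over $[\a_-,\a_+]$. The mean of $c^+-c^-$ under $\bigotimes_y\nu_{\rho_y}$ is a smooth function of finitely many $\rho_y$. Let $f_y(\rho)$ and $f_{yy'}(\rho)$ be its first and second partial derivatives at $\rho_y\equiv\rho$. Set
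$$q_0(u)=\Big(2\int_u^{\a_+}f\fa'\Big)^{1/2},\quad \bb=\sum_yyf_y,\quad
\la_0=\frac{\int\fa'q_0}{\int q_0},\quad \bb_*=-\frac{\int\bb\,q_0}{\int q_0}.$$

Let $d\ge3$. Under $\nu_\rho$ on $\Z_+^{\Z^d}$, put $\llan V,G\rran=\sum_x\Cov(V,\tau_xG)$ and
$$\|V\|_{-1}^2=\sup\big\{2\llan V,G\rran+\llan G,L_{ZR}G\rran:\ G\text{ bounded and local}\big\}.$$
Let $\Gamma_{ij}(\rho)$ be the corresponding inner products of the three functions
\begin{align*}
V^1&=g(\eta_0)-\fa-\fa'\cdot(\eta_0-\rho),\qquad V^2=c^+-c^--f-f'\cdot(\eta_0-\rho),\\
V^3&=\frac{g(\eta_0)}\fa c^+(\eta^{0,-})+\frac{\fa\,c^-(\eta^{0,+})}{g(\eta_0+1)}-c^+-c^--\frac{f\fa'}\fa\cdot(\eta_0-\rho),
\end{align*}
where $\fa$, $f$ and their derivatives are evaluated at $\rho$. By Lemma \ref{GK}, the $\Gamma_{ij}$ are finite and continuous. For a unit vector $n$, put $\beta_n=n\cdot(\bb+\bb_*)$ and $\ga_i=\Gamma_{i3}-f\Gamma_{i1}/\fa$. Define $\mathsf c(n)$ by
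\begin{equation}\label{cn}
\begin{aligned}
\mathsf c(n)\int q_0={}&\int(\fa'\ga_2-f'\ga_1)-\int\frac{\beta_n(u)}{q_0(u)}\Big(\int_{\a_-}^u\beta_nq_0\Big)du\\
&+\frac12\int q_0\Big\{\Big(\frac{q_0}{\fa'}\Big)'\sum_yf_y\,(y\cdot n)^2+\frac{q_0}{\fa'}\sum_{y,y'}f_{yy'}\,(y\cdot n)(y'\cdot n)\Big\}.
\end{aligned}
\end{equation}

\subsection{Main results}

Let $u_0\in C^5(\T^d)$ be positive, and let $\nu_0^N=\bigotimes_x\nu_{u_0(x/N)}$. Let $h=h_N\ge\log^2N$ be integers. With a constant $p_d$ fixed in Section \ref{s3}, we assume
\begin{equation}\label{range}
K\to\infty,\qquad K\le N^2h^{-p_d}\ \text{ if }d\ge3,\qquad K\le N^{4/3}h^{-p_d}\ \text{ if }d=2.
\end{equation}
To treat all regimes together, we measure time in units of
$$\mathsf t_N=\frac{N^2}{N^2+K^{3/2}},\qquad\text{and assume }\ \mathsf t_N\to1-\theta\ \text{ for some }\theta\in[0,1].$$
Thus $\theta=0$ means $K=o(N^{4/3})$. This is always so in $d=2$, where terms containing $\theta\mathsf c$ are read as zero. Let $\sw$ be the continuous viscosity solution \cite{CGG,ES,G} on $[0,\infty)\times\T^d$ of
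\begin{equation}\label{LS}
\partial_t\sw=|\nabla\sw|\Big\{(1-\theta)\la_0\dv\frac{\nabla\sw}{|\nabla\sw|}+\theta\,\mathsf c\Big(\frac{\nabla\sw}{|\nabla\sw|}\Big)\Big\},\qquad\sw(0)=u_0-\a_* .
\end{equation}
For $X\in\T^d$, let $\rho^N(t,X)$ be the average of $\eta^N_x(\mathsf t_Nt)$ over the box of radius $\lfloor\sqrt L\rfloor$ centered at the site nearest to $NX+K\mathsf t_Nt\,\bb_*$.

\begin{thm}\label{main}
Assume (De), (LG), (BR), (BS) and \eqref{range}. Let the initial law satisfy $H(\mu_0^N|\nu_0^N)=o(h)$. Then, for either sign and every compact set $\mathcal K\subset\{t>0,\ \pm\sw>0\}$,
$$\sup_{\mathcal K}|\rho^N-\a_\pm|\longrightarrow0\quad\text{in probability.}$$
\end{thm}

\begin{cor}\label{cor}
Suppose in addition that $\theta=0$, and that $\nabla u_0\ne0$ on $\Gamma_0=\{u_0=\a_*\}$. Let $\Gamma_t$, $t\le T$, be the classical flow from $\Gamma_0$ with velocity $\la_0\kappa$, and let $\chi_{\Gamma_t}$ equal $\a_\pm$ on the corresponding sides. If $(K/N)\bb_*\to\mathbf k$, then for $0<t\le T$ and $\phi\in C(\T^d)$,
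$$N^{-d}\sum_x\eta^N_x(t)\phi(x/N)\longrightarrow\int_{\T^d}\chi_{\Gamma_t}(X-t\mathbf k)\phi(X)\,dX\quad\text{in probability.}$$
\end{cor}

\begin{exa}\label{example}\rm
Take $g(k)=1(k\ge1)$, so that $\nu_\rho(\eta_0\ge j)=\fa^j$. Let
$$c^-=1(\eta_0\ge3)+\tfrac{11}{16}1(\eta_0\ge1),\qquad \psi(k)=\tfrac321(k\ge2)+\tfrac3{32}.$$
Both choices of $c^+$ below give $f=-(\fa-\frac14)(\fa-\frac12)(\fa-\frac34)$ and satisfy the assumptions of \cite{EFHPS}.

If $c^+=\psi(\eta_{e_1})$, then $\bb=3\fa\fa'e_1$, so $\bb_*\ne0$. Convergence to $\chi_{\Gamma_t}$ therefore fails when $K/N$ has a positive limit.

If $c^+=\frac12\{\psi(\eta_{e_1})+\psi(\eta_{-e_1})\}$ and $d\ge3$, then $\bb=0$. An integration by parts in \eqref{cn} gives $\{\mathsf c(e_1)-\mathsf c(e_2)\}\int q_0=\frac32\int f\fa\fa'>0$. Since $\mathsf c$ is even, a flat slab normal to $e_1$ or to $e_2$ changes its width whenever $\theta>0$. So mean curvature flow fails in every frame.
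\end{exa}

We next state the two parts of the proof. In both, the process starts from $\nu_0^N$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-ch}$, for some $c>0$ and all large $N$. This allows unions of $N^C$ bad events with a common $c$.

We use the \emph{layer variables} $\tau=Kt$ and $y=x/L\in R\T^d$, where $t$ is the time of $\eta^N$. Let $\cF_n$ be the history up to $\tau=n$, with $\cF_{-1}$ trivial. Fix a compact interval $I\subset(0,\infty)$ whose interior contains $\a_\pm$ and the range of $u_0$. Put
$$\vt=R^{-1}+L^{-2},\qquad\vs=h^{3/4}L^{-(d\wedge3)/2},\qquad\mathcal A(u)=\Delta\fa(u)+L^{-1}\bb(u)\cdot\nabla u+f(u).$$
For $d\ge3$, the second order correction is $\cB=\cB_0+\Delta\cB_1+\cB_2$, where
\begin{align*}
\cB_0[u]&=\frac1{12}\sum_i\partial_i^4\fa(u)+\frac12\sum_xf_x(u)(x\cdot\nabla)^2u+\frac12\sum_{x,x'}f_{xx'}(u)(x\cdot\nabla u)(x'\cdot\nabla u),\\
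\cB_i[u]&=\Gamma_{i1}(u)\frac{\Delta\fa(u)}{\fa(u)}+\Gamma_{i3}(u),\qquad i=1,2.
\end{align*}
For $0<\e<1$, define $\cB^\e[u]$ in two steps. Replace the $\Gamma_{ij}$ by smooth functions within $\e$ of them on $I$. Then convolve with a smooth mollifier of radius $\e$. For $d=2$ put $\cB^\e=0$.

\begin{thm}\label{thmA}
There is $C_0$ such that, for each $\e$ and all large $N$, there is a continuous random function $v$ on $[0,\infty)\times R\T^d$ with the following properties.
\begin{enumerate}
\item $v$ takes values in $I$, is uniformly bounded in $C^3$ in space, starts from $u_0(\cdot/R)$, and solves
\begin{equation}\label{forced}
\partial_\tau v=\mathcal A(v)+L^{-2}\cB^\e[v]+\xi .
\end{equation}
\item On $[n,n+1)$, $\xi$ is $\cF_n$-measurable, and there is an $\cF_{n-1}$-measurable function $u^n$ with $u^n(n)=v(n)$ and $|v-u^n|+|\xi|\le C\vs$.
\item W.o.p., for all $n\le N^3$, $|\E[\xi|\cF_{n-1}]|\le C_0\e\vt$ on $[n,n+1)\times R\T^d$.
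\item W.o.p., the averages of $\eta^N$ over boxes of radius $\lfloor\sqrt L\rfloor$ are uniformly within $o(1)$ of $v$, for $\tau\le N^3$.
\end{enumerate}
\end{thm}

Let $O$ be the set of points of $[0,\infty)\times\T^d$ having a neighborhood on which $\rho^N\le\a$ w.o.p., for some $\a<\a_*$. This set is deterministic and relatively open.

\begin{thm}\label{thmB}
(1) On each compact subset of $O\cap\{t>0\}$, w.o.p.\ $\sup|\rho^N-\a_-|\le o(1)$.

(2) For each unit vector $n_0$ and $\e'>0$ there is $C_*$ with the following property. Let $B\subset\T^d$ be an open ball and $0\le t_0<t_1$. Let $\sd$ be continuous on $[t_0,t_1]\times\bar B$, and smooth with $|\nabla\sd|=1$ near its zero set. Suppose that, on the zero set,
\begin{equation}\label{strict}
\partial_t\sd>(1-\theta)\la_0\Delta\sd+\theta\mathsf c(n_0)+\e'+C_*|\nabla\sd-n_0| .
\end{equation}
Suppose that each point of the parabolic boundary with $\sd\le0$ either lies in $O$, or has the form $(0,X)$ with $X\in B$ and $u_0(X)<\a_*$. Then $\{\sd<0\}\cap([t_0,t_1)\times B)\subset O$.
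\end{thm}

\subsection{Proof of Theorem \ref{main}}

We use three standard facts about \eqref{LS}; see \cite[Chapters 2--4]{G} and \cite{BG}. Comparison holds between bounded periodic semicontinuous sub and super solutions. A continuous nondecreasing function of a solution is a solution. Finally, a test function with vanishing gradient needs to be checked only if its Hessian also vanishes, and the subsolution condition is then $\partial_t\phi\le0$.

Let $Z$ be the complement of $O$. If $C_2$ is large, the small shrinking balls
$$\sd=|X-X_1|-\sqrt{\varrho^2-C_2(t-t_0)}$$
satisfy \eqref{strict}, for any one fixed choice of $n_0$ and $\e'$. Taking $t_0=0$ shows that $Z\cap\{t=0\}\subset\{u_0\ge\a_*\}$.

We claim that $1_Z$ is a subsolution. Only points of $Z$ need checking. Let $1_Z-\phi$ have a local maximum at $(t_1,X_1)\in Z$, with $t_1>0$ and $\phi(t_1,X_1)=0$. Near this point, $\{\phi<0\}\subset O$.

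Suppose that $\nabla\phi\ne0$ there and that the subsolution inequality fails. Let $n_0$ be the direction of $\nabla\phi$. Let $\sd$ be the signed distance to the zero set of $\phi+|X-X_1|^4+(t-t_1)^2$, with the sign of this function. For small $\e'$, \eqref{strict} holds throughout a small cylinder centered at $(t_1,X_1)$. On its boundary, $\{\sd\le0\}\subset O$, and hence $\{\sd\le c\}\subset O$ for some $c>0$. Theorem \ref{thmB}, applied to $\sd-c$, gives the contradiction $(t_1,X_1)\in O$.

Suppose next that $\nabla\phi=0$, $\nabla^2\phi=0$ and $\partial_t\phi>0$. For $t_0<t_1$ close to $t_1$, the ball $|X-X_1|^2\le2C_2(t_1-t_0)$ lies in $O$ at time $t_0$. A shrinking ball gives the same contradiction. This proves the claim.

By comparison, $1_Z\le\Upsilon(\sw)$ for every continuous nondecreasing $\Upsilon\ge1_{[0,\infty)}$. Thus $\{\sw<0\}\subset O$, and Theorem \ref{thmB}(1) gives the assertion for $\a_-$, w.o.p. The proof of Theorem \ref{thmB} uses only Theorem \ref{thmA} and is invariant under $v\mapsto-v$, so the assertion for $\a_+$ follows too. The entropy inequality
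$$\P_{\mu_0^N}(\Omega')\le\frac{\log2+H(\mu_0^N|\nu_0^N)}{\log(1/\P_{\nu_0^N}(\Omega'))}$$
transfers both assertions to $\mu_0^N$. \qed

Corollary \ref{cor} follows, because $\rho^N$ is bounded w.o.p.\ and the level set flow agrees with the classical flow while the latter exists.

\section{Good configurations and a Boltzmann--Gibbs principle}\label{s3}

From now on $N$ is large. Constants $C,c>0$ may depend on the model, $u_0$ and $\e$, unless we say otherwise.

\subsection{Scales and notation}

Put
$$A=h^{4d+10},\qquad \ell_0=A^4,\qquad r_0=A^{2d+6},\qquad\de(\ell)=\max(\ell^{-d/2},L^{-3/2}).$$
Let $\fl=1$ if $d\ge3$, and $\fl=A^5$ if $d=2$. We take $p_d=2(d+7)(2d+6)(4d+10)$. Then \eqref{range} gives
\begin{equation}\label{scales}
L\ge r_0^{d+7},\qquad h^8\vs^2=o(\vt),\qquad\text{and}\quad r_0^3L^{-2}=o(\vt)\ \text{ if }d=2.
\end{equation}
The letter $r$ denotes an integer in $[r_0,L/r_0]$. We write $B(z,m)$ for the box of radius $m$ about $z$. Given $z$ and $r$, let $\La_k=B(z,kr)$ for $1\le k\le2h$. These boxes do not wrap around the torus.

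Given densities $u_x\in I$, let
$$\nu=\bigotimes_x\nu_{u_x},\qquad\fa_x=\fa(u_x),\qquad w_x=\eta_x-u_x,\qquad\om_x=g(\eta_x)/\fa_x-1.$$
The adjoint in $L^2(\nu)$ of $\partial_xF=F(\eta^{x,+})-F$ is $\partial_x^*F=(1+\om_x)F(\eta^{x,-})-F$. For a probability measure $\mu$, define the measure $\mu^x$ by
$$\mu^x(F)=E_\mu[(1+\om_x)F(\eta^{x,-})],\qquad\text{so that}\quad E_\mu[\partial_x^*F]=(\mu^x-\mu)(F).$$
Let $\He(m,m')=\|\sqrt m-\sqrt{m'}\|_{\ell^2}$. Its square is jointly convex and decreases under taking marginals. Also,
\begin{equation}\label{Hel}
|(m-m')(F)|\le\He(m,m')\big\{m(F^2)^{1/2}+m'(F^2)^{1/2}\big\}.
\end{equation}
With subscripts denoting marginals, the local entropy and Dirichlet form are
$$H_B=H(\mu_B|\nu_B),\qquad D_B=\sum_{\text{bonds }\{x,y\}\subset B}\He(\mu_B^x,\mu_B^y)^2 .$$
Both increase with $B$, and $H_B$ is superadditive over disjoint sets. We abbreviate $H_k=H_{\La_k}$ and $D_k=D_{\La_k}$.

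A \emph{local family} consists of functions $V_x$ depending only on $\eta_{x+S}$, for a fixed finite set $S$, with $|V_x|\le C(1+\sum_{y\in x+S}\eta_y)$. The best such $C$ is its norm. Since $\max_I\fa<\fa^*$,
\begin{equation}\label{tail}
\nu_\rho(j)\le Ce^{-c(j-k)}\nu_\rho(k),\qquad j\ge k,\ \rho\in I.
\end{equation}
So local families have exponential moments. The entropy inequality and superadditivity then give
\begin{equation}\label{first}
\sum_{x\in\La_k}|E_\mu V_x-E_\nu V_x|\le C\big(\sqrt{|\La_k|H_{k+1}}+H_{k+1}\big).
\end{equation}

Fix a smooth probability density supported in $[1,2]^d$. Let $\mathsf p_\ell$ be its dilation by $\ell$, restricted to $\Z^d$ and normalized. Put $[F]_x^\ell=\sum_y\mathsf p_\ell(y)F_{x+y}$. For $a\in\{\frac12,1,2\}$, we call $\eta$ \emph{$a$-good} if, for all $x$ and $r$,
\begin{itemize}
\item[(G1)] $\eta_x\le aA$;
\item[(G2)] $|[\om]^{\ell_0}_x|\le aA^{-2}$, and the average of $(1+\eta_y)^3$ over $B(x,\ell_0)$ is at most $aC_I$;
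\item[(G3)] $|[w]_x^\ell|\le ah\de(\ell)$ for $\ell=r/h^4$.
\end{itemize}
Here $C_I=4\max_{\rho\in I}E_{\nu_\rho}(1+\eta_0)^3$.

\subsection{Integration by parts and flows}

The quantity to be estimated is the second order remainder
$$\cR_\mu(V)=E_\mu V-E_\nu V-\sum_y\Cov_\nu(V,\eta_y)E_\mu\om_y .$$

\begin{lem}\label{stein}
For a local family $V_x$ there are local families $F_{x,y}$, $y\in x+S$, continuous in norm with respect to the densities, such that
$$V_x-E_\nu V_x=\sum_y\partial_y^*F_{x,y},\qquad\cR_\mu(V_x)=\sum_y(\mu^y-\mu)(F_{x,y}-E_\nu F_{x,y}).$$
\end{lem}

\begin{proof}
Write $V_x-E_\nu V_x$ as a sum of martingale differences $V_{x,y}$, each centered in $\eta_y$. With the other coordinates frozen, set
$$F_{x,y}(k)=\nu_{u_y}(k)^{-1}\sum_{j>k}V_{x,y}(j)\nu_{u_y}(j).$$
Then $\partial_y^*F_{x,y}=V_{x,y}$, and \eqref{tail} gives the growth bound and the continuity. The second identity follows from $\Cov_\nu(\partial_y^*F,\eta_z)=1_{y=z}E_\nu F$ and $\partial_y^*1=\om_y$.
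\end{proof}

Let $\mathsf u$ be the uniform law on $B(0,r)$, and $\mathsf q=\mathsf u*\mathsf u$. Join $0$ to each $y$ by a simple lattice path within bounded distance of the segment $[0,y]$, and send mass $\mathsf q(y)$ along it. Let $\Phi_i^r(y)$ be the net flow from $y$ to $y+e_i$. At most $Cr^d(1+|y|)^{1-d}$ of the paths pass through $y$. Hence
\begin{equation}\label{flow}
\begin{gathered}
|\Phi_i^r(y)|\le C(1+|y|)^{1-d}1_{B(0,3r)}(y),\\
\mu^x-\sum_y\mathsf q(y)\mu^{x+y}=\sum_{y,i}\Phi_i^r(y)(\mu^{x+y}-\mu^{x+y+e_i}).
\end{gathered}
\end{equation}

\subsection{A Boltzmann--Gibbs principle}

In the next two statements, $\mu$ is carried by $2$-good configurations.

\begin{thm}\label{BG}
For every local family $V_x$,
\begin{equation}\label{BGeq}
\sum_{x\in\La_k}|\cR_\mu(V_x)|\le C\sqrt{D_{k+5}\big(\fl|\La_k|+A^3r^2H_{k+5}\big)}+CA^2\big(H_{k+5}+r^{-d}|\La_k|\big).
\end{equation}
Moreover, let $d\ge3$, $m\ge1$, and let $F_x$ be a local family with $E_\nu F_x=0$. Then
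\begin{equation}\label{BGtail}
\sum_{x\in\La_k}\Big|(\mu^x-\mu)(F_x)-\sum_{|y|<m,\,i}\Phi^r_i(y)(\mu^{x+y}-\mu^{x+y+e_i})(F_x)\Big|
\end{equation}
obeys the same bound with $\fl$ replaced by $m^{-1}+A^{-1}$.
\end{thm}

\begin{prop}\label{LSI}
For $\ell=r/h^4$, we have $H_k\le Ch^2\big(\ell^2D_{k+5}+h^2\de(\ell)^2|\La_k|\big)$.
\end{prop}

\subsection{The Green--Kubo coefficients}

Let $d\ge3$ and $\nu=\nu_\rho$ on $\Z_+^{\Z^d}$. Write $\lan\cdot,\cdot\ran$ for the inner product of $L^2(\nu)^d$. Let $\Phi$ be a pointwise limit of $\Phi^r$ as $r\to\infty$. It is a square summable unit flow from $0$ to infinity. For local $F$ and $G$, and for $V-E_\nu V=\sum_y\partial_y^*F_y$ as in Lemma \ref{stein}, put
\begin{gather*}
\mathbf j(F)_i=-\sum_y\Phi_i(y)\tau_{-y}(F-E_\nu F),\qquad\mathbf J(V)=\sum_y\mathbf j(\tau_{-y}F_y),\\
(\nabla G)_i=(\partial_{e_i}-\partial_0)\sum_x\tau_xG .
\end{gather*}
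Let $\Pi$ be the projection onto $\mathcal G$, the closure of $\{\nabla G:G\text{ bounded and local}\}$.

\begin{lem}\label{GK}
(1) $\lan\mathbf J(V^i),\nabla G\ran=\llan V^i,G\rran$, and $\Gamma_{ij}=\fa^{-1}\lan\Pi\mathbf J(V^i),\mathbf J(V^j)\ran$.

(2) A centered $\Xi\in L^2(\nu)^d$ lies in $\mathcal G$ if and only if there is a shift invariant linear functional $\cL$, on local functions of linear growth, such that for all bounded local $F$,
\begin{equation}\label{closed}
\cL(\partial_0^*F)=\lan\Xi,\mathbf j(F)\ran,\qquad\cL\big((\partial_{e_i}^*-\partial_0^*)F\big)=E_\nu[\Xi_iF].
\end{equation}

(3) The $\Gamma_{ij}$ are continuous in $\rho$.
\end{lem}

\section{The particles follow a forced PDE: Proof of Theorem \ref{thmA}}\label{s4}

In this section, $s$ and $t$ are microscopic times, and $\eta(t)$ has generator $L_{ZR}+L^{-2}L_G$. For a function of the layer variables we write $u_x(t)=u(t/L^2,x/L)$.

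\subsection{The reference profile}

We define $u^n$ on $[n,n+2]$ recursively, starting from $u^0(0)=u_0(\cdot/R)$. Given $u^n(n)$, solve from this initial value
$$\partial_\tau\bar u^n=\mathcal A(\bar u^n),\qquad\partial_\tau u^n=\mathcal A(u^n)+L^{-2}\cB^\e[\bar u^n].$$
Let $\zeta_n$ be the value at time $n+1$ of the solution of
\begin{equation}\label{lin}
\partial_\tau\zeta=\Delta(\fa'(u^n)\zeta)+f'(u^n)\zeta,\qquad\zeta(n)=\pi_n:=L^{-d}\sum_x(\eta_x-u_x^n)(nL^2)\,\de_{x/L}.
\end{equation}
Let $\hat\zeta_n=\zeta_n$ if $\|\zeta_n\|_{C^{d+8}}\le\vs$, and $\hat\zeta_n=0$ otherwise. Put
$$u^{n+1}(n+1)=u^n(n+1)+\hat\zeta_n .$$
Thus a deviation observed at time $n$ is corrected at time $n+1$. This delay makes $u^n$ measurable with respect to $\cF_{n-1}$.

Since $f$ points strictly inward at the ends of $I$, comparison with spatially constant solutions keeps every $u^n$ in $I$. It also keeps $u^n+(\tau-n)\hat\zeta_n$ in $I$ for $\tau\le n+1$. The interior estimates for uniformly parabolic equations \cite[Chapters IV, V]{LSU} bound all derivatives of $u^n$ on $[n+\frac12,n+2]$. Schauder estimates then bound $u^n$ on $[n,n+2]$ in the parabolic H\"older space of order $9/2$, and of order $d+15/2$ if $n\ge1$. For large $N$ these bounds do not depend on $\e$. Also, $|u^{n+1}-u^n|\le C\vs$ on $[n+1,n+2]$. Let $\Delta^1$ be the lattice Laplacian. Taylor's formula gives, for $u=u^n$,
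\begin{equation}\label{consist}
\Delta^1\fa_x+L^{-2}E_\nu[c_x^+-c_x^-]-\partial_tu_x=L^{-4}\big(\cB_0[u]-\cB^\e[u]+o(1)\big).
\end{equation}

Let $\ft$ be the first time $t$ at which $\eta(t)$ is not $1$-good for the profile $u^n(t/L^2)$ with $n=\lfloor t/L^2\rfloor$. We shall show that $\ft>(N^3+2)L^2$ w.o.p.

Our probability estimates use the following device. Fix $n$ and $t_1\in[nL^2,(n+2)L^2]$. Let $\P'$ be the law of the process given $\cF_{n-1}$, and consider
\begin{equation}\label{Q}
Q=\P'(\,\cdot\,|\Omega'),\qquad\text{where }\ \Omega'\subset\{\ft>t_1\}\ \text{ and }\ \P'(\Omega')\ge e^{-h}.
\end{equation}
If an estimate valid for all such $Q$ is incompatible with a given $\Omega'$, then $\P(\Omega')\le e^{-h}$.

Let $\mu=\mu_s$ be the law of $\eta(s)$ under $Q$. As reference profile we take $u^{n-1}$ before time $nL^2$, and $u^n$ from then on. This profile is deterministic under $\P'$. With respect to it, $\mu_s$ is carried by $2$-good configurations for $(n-1)_+L^2\le s\le t_1$.

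\subsection{Local relative entropy}

Put
$$e(r)^2=\fl r^2L^{-4}+h^{4d+8}\de(r)^2,\qquad\mathsf E(r)=\fl L^{-2}+A^3\de(r)/r .$$

\begin{prop}\label{ent}
Let $Q$ be as in \eqref{Q}, let $t\in[nL^2,t_1]$, and put $J_k=[t-kr^2,t]\cap[0,\infty)$. For all $z$ and $r$,
\begin{equation}\label{enteq}
\sup_{J_1}H_{10}+\int_{J_1}D_{10}\,ds\le Cr^de(r)^2.
\end{equation}
Consequently, for local families $V_x$, possibly depending on time,
\begin{equation}\label{cyl}
\begin{aligned}
\int_{J_1}\sum_{x\in\La_1}|\cR_\mu(V_x)|\,ds&\le Cr^{d+2}\mathsf E(r),\\
\int_{J_1}\sum_{x\in\La_1}|E_\mu V_x-E_\nu V_x|\,ds&\le Cr^{d+2}e(r).
\end{aligned}
\end{equation}
\end{prop}

The flux of entropy through the boundary of a box requires an elementary inequality.

\begin{lem}\label{elem}
Let $p=1/r$, $|\iota|\le p$, $a\ge0$ and $0\le b\le CA$. Put $l=(a^p-1)/p$, $X=|\sqrt a-\sqrt b|$ and $Y=|\sqrt b-1|$. Then
$$G:=(1+\iota)bl-a^{1-p}l-\iota(a-1)\le Ch(X^2+XY+pY^2).$$
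\end{lem}

\begin{proof}
Let $Z=X+Y\ge|\sqrt a-1|$. It suffices to show $G\le C(XZ+pZ^2)\log^2A$.

If $a\ge A^3$, then $G\le-\frac a{2p}(1-a^{-p})+pa\le0$.

If $a\le1/4$, then $-|\log a|\le l<0$. The bounds $a^{1-p}-a\le pa^{1-p}|\log a|$ and $a-b\le2\sqrt aX$ give $G\le C(X+p)$. This suffices, since $Z\ge1/2$.

In the remaining range, $a^p\le2$ and $|l|\le C\min(1,Z/\sqrt a)\log A$. Write
$$G=(1+\iota)l(b-a)+pa^{1-p}l^2+\iota(al-a+1),$$
and use $|b-a|\le X(2\sqrt a+X)$ and $|al-a+1|\le CZ^2\log A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ent}]
\emph{Step 1: the cost of conditioning.} Let $j_s(\eta,\eta')$ be $\mu_s(\eta)$ times the rate of the jump $\eta\to\eta'$. Let $\tilde\jmath_s(\eta,\eta')ds$ be the mean number of such jumps under $Q$. Only finitely many configurations occur, and $Q\le e^h\P'$. So $\tilde\jmath$ is bounded and $\mu_s$ is Lipschitz in $s$. For bounded deterministic $\la_s(\eta,\eta')$, the exponential martingale and Jensen's inequality give $\int\sum\{\tilde\jmath\la-j(e^\la-1)\}\le h$. Optimizing in $\la$,
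$$\int\sum\mathcal C\,ds\le h,\qquad\mathcal C:=\tilde\jmath\log(\tilde\jmath/j)-\tilde\jmath+j .$$
We shall use Young's inequality in the form
\begin{equation}\label{young}
\tilde\jmath\la\le p^{-1}\{\mathcal C+j(e^{p\la}-1)\}.
\end{equation}

\emph{Step 2: entropy production.} Let $B=B(z,m)$ with $kr\le m<(k+1)r$, and let $F=\mu_B/\nu_B$. Away from time $nL^2$,
$$\frac d{ds}H_B\le\sum\tilde\jmath(\eta,\eta')\log\frac{F(\eta')}{F(\eta)}-\sum_{x\in B}\partial_s\log\fa_x\,E_\mu w_x$$
in the integrated sense. To deal with zeros of $F$, truncate $\log F$ from below and use monotone convergence. The positive part is integrable by \eqref{young}.

Apply \eqref{young} with $p=1/r$ to jumps across $\partial B$, and with $p=1/2$ to all other jumps. Then average over the $r$ values of $m$. A bond crosses $\partial B$ for at most one $m$, so the terms containing $\mathcal C$ contribute at most $3h$. For the other terms, note that for a configuration $\xi$ on $B$ we have $F(\xi^{x,+})=\mu^x_B(\xi)/\nu_B(\xi)$. Moreover, the flux $j$ from $\xi^{x,+}$ along a given bond at $x$ is $\fa_x\mu_B^x(\xi)$.

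A bond $\{x,y\}\subset B$ therefore contributes at most
$$-(\fa_x+\fa_y)\He(\mu_B^x,\mu_B^y)^2+(\fa_y-\fa_x)E_\mu[\om_x-\om_y].$$

For a bond with $x\in B$ and $y\notin B$, apply Lemma \ref{elem} with
$$a=\mu_B^x/\mu_B,\qquad b=\mu_B^y/\mu_B=E_\mu[1+\om_y|\eta_B],\qquad\iota=\fa_y/\fa_x-1=O(1/L).$$
Configurations with $\mu_B(\xi)=0$ correspond to the limit $a\to\infty$. After multiplication by $1/r$, the contribution is at most
$$r^{-1}(\fa_y-\fa_x)E_\mu\om_x+h^{-1}\He(\mu_B^x,\mu_B^y)^2+Ch^3r^{-2}\He(\mu_B^y,\mu_B)^2 .$$
Let $H'$ be the relative entropy of the law of $\eta_y$ given $\eta_B$. The entropy inequality gives $|b-1|\le C(\sqrt{H'}+H')$, and hence $(\sqrt b-1)^2\le CH'$. By superadditivity and the chain rule,
\begin{equation}\label{shell}
\sum_m\ \sum_{y\text{ adjacent to }B}\He(\mu_B^y,\mu_B)^2\le C\sum_m\big(H_{B(z,m+1)}-H_{B(z,m)}\big)\le CH_{k+1}.
\end{equation}

Consider next the Glauber jumps at $x\in B$. If $c_x^\pm$ depend only on $\eta_B$, then $2(\sqrt a-1)\le a-1$ shows that these jumps contribute at most $L^{-2}E_\mu W_x$, where
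$$W_x=\partial_x^*\big(c_x^+-\fa_xc_x^-(\eta^{x,+})/g(\eta_x+1)\big).$$
Otherwise $x$ is within bounded distance of $\partial B$. By (BR), the contribution is then at most $CL^{-2}\He(\mu_B^x,\mu_B)$. Bound this by the triangle inequality along a shortest path from $x$ out of $B$, and use \eqref{shell}. By \eqref{first}, we may then write $L^{-2}E_\mu W_x$ for these sites too. The total error, after averaging in $m$, is at most
$$CL^{-2}r^{-1}\big\{\sqrt{|\La_k|(D_{k+2}+H_{k+2})}+H_{k+2}\big\}\le L^{-4}|\La_k|+Cr^{-2}(D_{k+2}+H_{k+2}).$$

The terms not yet estimated add up to $L^{-2}\sum_{x\in B}E_\mu U_x$, where
\begin{equation}\label{U}
U_x=L^2(\Delta^1\fa_x)\,\om_x-L^2(\partial_s\log\fa_x)\,w_x+W_x .
\end{equation}
This is a centered local family. By \eqref{consist}, $\Cov_\nu(U_x,\eta_y)=1_{x=y}O(L^{-2})$. So Theorem \ref{BG} and \eqref{first} apply. As $L\ge rr_0$, for any $\ga>0$ they bound the sum by
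$$\ga D_{k+6}+Cr^{-2}H_{k+6}+C_\ga(\fl L^{-4}+r^{-d-2})|\La_k|.$$

At time $nL^2$ the profile jumps by at most $\vs$. By \eqref{first}, applied to single sites, this replaces $H_B$ by at most $2H_B+C\vs^2|B|$. Altogether, for $s\le s'$ and any fixed $\ga>0$,
\begin{equation}\label{cacc}
\begin{aligned}
H_k(s')+c\int_s^{s'}D_k\le{}&2H_{k+1}(s)+Ch^2\de(r)^2|\La_k|\\
&+\int_s^{s'}\Big\{\ga D_{k+6}+\frac{h^4}{r^2}H_{k+6}+C_\ga(\fl L^{-4}+r^{-d-2})|\La_k|\Big\}.
\end{aligned}
\end{equation}

\emph{Step 3: iteration.} Let $X_k=\sup_{J_k}H_k+\int_{J_k}D_k$. If $t\ge(k+1)r^2$, average \eqref{cacc} over $s\in J_{k+1}\setminus J_k$. Otherwise $n=0$, and we take $s=0$, where the entropy is at most $h$. Proposition \ref{LSI} gives
$$h^4r^{-2}H_{k+6}\le Ch^{-2}D_{k+11}+Ch^{4d+8}r^{-2}\de(r)^2|\La_k|.$$
With $\ga$ small, we obtain for $k\le h$
$$X_k\le\tfrac12X_{k+11}+Ck^{d+1}r^de(r)^2 .$$
By (G1), $X_k\le N^C$. Since $h\ge\log^2N$, iteration proves \eqref{enteq}.

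Theorem \ref{BG} now bounds the first integral in \eqref{cyl} by $Cr^{d+2}\{\sqrt\fl\,e(r)/r+A^2e(r)^2\}$. This is at most $Cr^{d+2}\mathsf E(r)$, because $\de(r)\le1/r$. The second bound follows from \eqref{first}.
\end{proof}

\subsection{Identification of the second order term}

Let $d\ge3$ and $r=\lfloor L/r_0\rfloor$. Then $e(r)\le CrL^{-2}$ and $\mathsf E(r)\le CL^{-2}$. For $t\in[nL^2+r^2,t_1]$, let $\Av$ be the average over $(s,x)\in J_1\times\La_1$ with weight $\chi((t-s)/r^2,(x-z)/r)$. Here $\chi\ge0$ is a fixed nonzero smooth function with compact support in $(0,1)\times(-1,1)^d$.

\begin{prop}\label{resp}
Let $V^i_x$ be $\tau_xV^i$ at density $u_x$. For $i=1,2$, uniformly in $n$, $t$, $z$ and $Q$,
$$L^2\Av\cR_\mu(V_x^i)=\cB_i[u^n](t/L^2,z/L)+o(1).$$
\end{prop}

\begin{proof}
Take any sequence of the parameters, and take all limits along a free ultrafilter. On the cylinder, $u^n$ and $\Delta\fa(u^n)$ tend uniformly to constants $\rho$ and $k$. Hence $\tau_{-x}U_x$ tends in norm to $U=(k/\fa)V^1+V^3$.

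By \eqref{cyl}, $\cL(V)=\lim L^2\Av\cR_\mu(\tau_xV)$ is a linear functional on local functions of linear growth. It is unchanged if $\tau_xV$ is perturbed by a local family of norm $o(1)$. In particular, it is shift invariant.

Let $F$ be local with linear growth. By \eqref{Hel} and \eqref{enteq},
$$\lim L^2\big|\Av(\mu^{x+e_i}-\mu^x)(\tau_xF)\big|\le C\|F\|_{L^2(\nu_\rho)}.$$
Indeed, by (G1) and \eqref{cyl}, the averaged second moments in \eqref{Hel} are within $CA^2e(r)+o(1)$ of $E_{\nu_\rho}F^2$. So there is a centered $\Xi\in L^2(\nu_\rho)^d$ such that, for centered $F$,
$$\lim L^2\Av(\mu^{x+e_i}-\mu^x)(\tau_xF)=E_{\nu_\rho}[\Xi_iF].$$
In the same normalization, \eqref{BGtail} is $O(m^{-1/2})$ in the limit. Letting $m\to\infty$ gives
$$\lim L^2\Av(\mu^x-\mu)(\tau_xF-E_\nu\tau_xF)=\lan\Xi,\mathbf j(F)\ran .$$
Thus \eqref{closed} holds, and $\cL(V)=\lan\Xi,\mathbf J(V)\ran$ by Lemma \ref{stein}. Lemma \ref{GK} shows that $\Xi\in\mathcal G$.

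To identify $\Xi$, take a bounded local $G$ and apply Dynkin's formula to $\Av(\tau_xG-E_\nu\tau_xG)$. The derivative of the weight contributes $O(e(r)/r^2)=o(L^{-2})$. Up to $\ft$, the martingale has jumps and predictable variation at most $Cr^{-d-2}$. Its $Q$-mean is therefore $O(\sqrt h\,r^{-(d+2)/2})=o(L^{-2})$. By \eqref{U},
$$E_\nu[(L_{ZR}+L^{-2}L_G)G]-\partial_sE_\nu G=L^{-2}\sum_yE_\nu[U_yG].$$
Also $\Av(E_\mu-E_\nu)L_G\tau_xG\to0$. We conclude that
$$\lim L^2\Av(E_\mu-E_\nu)L_{ZR}\tau_xG=-\llan U,G\rran .$$
On the other hand,
$$E_\mu L_{ZR}G=\sum_{\{x,y\}}\big\{\fa_x(\mu^x-\mu^y)+(\fa_x-\fa_y)\mu^y\big\}(\partial_yG-\partial_xG).$$
After averaging, the second part equals $E_\nu L_{ZR}G$ up to $O(e(r)/L)=o(L^{-2})$. Hence $\fa\lan\Xi,\nabla G\ran=\llan U,G\rran$ for all $G$. Since $\Xi\in\mathcal G$, this means $\Xi=\fa^{-1}\Pi\mathbf J(U)$. Therefore $\cL(V^i)=(k/\fa)\Gamma_{i1}+\Gamma_{i3}$.
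\end{proof}

\subsection{The density field}

A \emph{bump of width $\ell$} is a function $\psi$ supported in some $B(z,2\ell)$, with $|\nabla^j\psi|\le\ell^{-d-j}$ for $j\le4$. Given $t\in[nL^2,(n+2)L^2]$, solve the dual of \eqref{lin},
$$\partial_s\phi+\fa'(u^n)\Delta\phi+L^{-2}f'(u^n)\phi=0,\qquad\phi(t)=\psi .$$
For $\ell\le L$, Gaussian bounds and local Schauder estimates \cite[Chapter IV]{LSU} give
\begin{equation}\label{gauss}
|\nabla^j\phi(s,x)|\le C\varrho^{-d-j}e^{-|x-z|/\varrho},\qquad j\le3,\quad\varrho^2=\ell^2+t-s .
\end{equation}
With $w=\eta-u^n$, Dynkin's formula reads
\begin{equation}\label{duh}
\sum_xw_x(t)\psi(x)=\sum_xw_x(nL^2)\phi(nL^2,x)+\mathcal M(\psi)+\mathcal E(\psi).
\end{equation}
Here $\mathcal M$ is a martingale increment, and $\mathcal E$ is the integral over $[nL^2,t]$ of
\begin{equation}\label{err}
\begin{aligned}
\sum_x\Big\{V_x^1\Delta^1\phi&+L^{-2}\phi\big(c_x^+-c_x^--E_\nu[c_x^+-c_x^-]-f'(u_x)w_x\big)\\
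&+\fa'(u_x)w_x(\Delta^1-\Delta)\phi+L^{-4}\phi\big(\cB_0[u^n]-\cB^\e[u^n]+o(1)\big)\Big\}.
\end{aligned}
\end{equation}

\begin{prop}\label{field}
Let $\psi$ be a bump of width $\ell=r/h^4$ or $\ell=L$. Outside an event of probability $Ce^{-h}$, on $\{\ft>t\}$,
$$|\mathcal M(\psi)|\le C\sqrt h\,\ell^{-d/2},\qquad
|\mathcal E(\psi)|\le\begin{cases}C\de(\ell),&\ell=r/h^4,\\ \sigma,&\ell=L.\end{cases}$$
Here $\sigma=Cr_0^3L^{-2}$ if $d=2$. If $d\ge3$, then $\sigma=C\e L^{-2}$ with $C$ independent of $\e$.
\end{prop}

\begin{proof}
By (G2) and \eqref{gauss}, the martingale stopped at $\ft$ has jumps and predictable variation at most $C\ell^{-d}$. Bernstein's inequality gives the first bound.

For the second, let $\Omega'$ be the event that $\ft>t$ and $\pm\mathcal E$ exceeds the bound. It suffices to estimate $E_Q\mathcal E$ for $Q$ as in \eqref{Q}. We have $E_\mu V_x^1=\cR_\mu(V_x^1)$. The bracket in the second term of \eqref{err} is $V_x^2$ up to a constant, and it is centered. Its linear part is small after summation:
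$$\Big|\sum_x\phi(s,x)\Cov_\nu(V_x^2,\eta_y)\Big|\le C\varrho^{-d-1}e^{-|y-z|/\varrho}.$$
Thus the mean of \eqref{err} is at most $CL^{-4}$ plus
$$C\varrho^{-d-2}\sum_xe^{-|x-z|/\varrho}\Big\{|\cR_\mu(V^1_x)|+|\cR_\mu(V_x^2)|+\frac{|E_\mu w_x|+|E_\mu\om_x|}\varrho\Big\}.$$
Cover space-time by cylinders of size $r$, and apply \eqref{cyl} together with $e(r)\le Cr\mathsf E(r)$.

If $\ell=r/h^4$, replacing $\varrho$ by $\varrho\vee r$ costs a factor $h^{4d+12}$. The time integral costs a factor $\log N$. So $|E_Q\mathcal E|\le CA^2\mathsf E(r)\le C\de(\ell)$.

If $\ell=L$, take $r=\lfloor L/r_0\rfloor$. Then $|E_Q\mathcal E|\le C\mathsf E(r)$, which settles $d=2$. For $d\ge3$, the terms with $E_\mu w_x$ and $E_\mu\om_x$ contribute $O(e(r)/L)=o(L^{-2})$. In layer variables, $L^d\phi$ and its Laplacian are equicontinuous with exponential decay, while $r/L\to0$. By \eqref{cyl}, we may therefore replace $\cR_\mu(V_x^i)$ by its cylinder average, and discard time intervals of length $r^2$ at both ends, with error $o(L^{-2})$. Proposition \ref{resp} then gives
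$$L^2E_Q\mathcal E=\iint L^d\phi\,\big(\cB[u^n]-\cB^\e[u^n]\big)\,dy\,d\tau+o(1).$$
Here the Laplacian in $\cB$ acts on $\phi$. By \eqref{gauss}, the integral is $O(\e)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Take a time grid with mesh of order $N^{-d-1}$ which contains the multiples of $L^2$. All estimates below hold simultaneously w.o.p., for the polynomially many grid times up to $(N^3+2)L^2$, centers and scales involved.

\emph{The corrections.} Take $t=(n+1)L^2<\ft$ and $\ell=L$, and use layer variables. Expand a function supported in a unit box in a Fourier series, multiplied by a fixed cutoff. The mode of frequency $m$, divided by $C(1+|m|)^4$, is a bump. Frequencies above a large power of $N$ are negligible, since $\mathcal M$ and $\mathcal E$ are bounded by $N^C\|\psi\|_{C^3}$. With a partition of unity, it follows that Proposition \ref{field} holds simultaneously for all $\psi$ such that $|\nabla^j\psi(y)|\le Ce^{-|y-y'|}$ for $j\le d+5$ and some $y'$.

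The kernel which maps $\pi_{n+1}$ to $\nabla^i\zeta_{n+1}(y')$, for $i\le d+8$, is such a function $\psi$. It is $\cF_n$-measurable. Suppose $\hat\zeta_n=\zeta_n$. The first term on the right of \eqref{duh} equals $\int\zeta_n\psi\,dy$. It cancels the jump of the profile at time $n+1$, up to a Riemann sum error. Hence
\begin{equation}\label{kick}
\nabla^i\zeta_{n+1}(y')=\mathcal M(\psi)+\mathcal E(\psi)+O(\vs L^{-2}).
\end{equation}
This is $o(\vs)$, so $\hat\zeta_{n+1}=\zeta_{n+1}$. To start the induction, note that $\zeta_0$ is a sum of independent centered terms. Bernstein's inequality, on a fine grid of points $y'$, gives $\|\zeta_0\|_{C^{d+8}}\le C\sqrt hL^{-d/2}$.

\emph{The configuration stays good.} At time $0$ it is $\frac12$-good w.o.p., by \eqref{tail} and the inequalities of Hoeffding and Bernstein. Let $t<\ft$ be a grid time. We show that $\eta(t)$ is $\frac12$-good.

For (G3) and $t\in[(n+1)L^2,(n+2)L^2)$, use \eqref{duh} with $\psi=\mathsf p_\ell(\cdot-x)$. The first term on the right is $O(\|\zeta_n\|_\infty)$, and $|u^{n+1}-u^n|\le C\vs$. So the deviation is at most $C\vs+C\sqrt h\,\de(\ell)\le\frac12h\de(\ell)$. For $t<L^2$, use $n=0$ and bound the first term by Bernstein's inequality.

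For (G1) and (G2), let $\Omega'$ be the event that $\ft>t$ and one of them fails at $x$ with $a=\frac12$. By \eqref{tail} and Hoeffding's inequality, the configurations on $B(x,r_0)$ which are bounded by $A$ and show this failure have $\nu$-measure at most
$$Ce^{-cA}+Ce^{-c\ell_0^d/A^6}\le Ce^{-cA}.$$
Under $Q$ we would thus have $H_{B(x,r_0)}(t)\ge cA$. But \eqref{enteq} with $r=r_0$ bounds this entropy by $Ch^{4d+8}=CA/h^2$. Hence $\P(\Omega')\le e^{-h}$.

Before $\ft$ the total jump rate is at most $CAN^d$. So w.o.p.\ each grid interval contains at most $h$ jumps up to and including $\ft$. These jumps, together with the change of the profile by $O(\vs)$, cannot turn a $\frac12$-good configuration into one that is not $1$-good. Therefore $\ft>(N^3+2)L^2$ w.o.p.

\emph{Conclusion.} Put $v=u^n+(\tau-n)\hat\zeta_n$ on $[n,n+1]$. It is continuous and solves \eqref{forced} with
$$\xi=\hat\zeta_n-(\tau-n)\mathcal A'(u^n)\hat\zeta_n+O(\vs^2)+o(L^{-2}).$$
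This gives (1) and (2).

In \eqref{kick}, the martingale stopped at $\ft$ has mean zero and bounded second moment given $\cF_n$. By Markov's inequality, w.o.p.\ the exceptional events above have conditional probability at most $N^{-10}$ given each $\cF_n$. Hence $\|\E[\hat\zeta_{n+1}|\cF_n]\|_{C^2}\le C\sigma+o(L^{-2})$, and likewise for $\hat\zeta_0$. With \eqref{scales}, this gives (3).

Finally, the averages of $w$ and of $[w]^{r_0/h^4}$ over a box of radius $\lfloor\sqrt L\rfloor$ differ by $O(Ar_0/\sqrt L)$. So (4) follows from (G3). \qed

\section{Generation and propagation of the interface: Proof of Theorem \ref{thmB}}\label{s5}

We pass to the moving frame, replacing $v(\tau,y)$ by $v(\tau,y+\tau\bb_*/L)$ and $\bb$ by $\bb+\bb_*$. Thus $\int\bb q_0=0$. By Theorem \ref{thmA}(4), w.o.p.
$$\rho^N(t,X)=v(Rt/\vt,RX)+o(1).$$
Note that $1/(R\vt)\to1-\theta$ and $L^{-2}/\vt\to\theta$. In this section,
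$$a=\fa',\qquad s=(C_0\e\vt)^{1/2},\qquad M=\min(h^2,\sqrt R).$$
We have $\log R\ll M\ll R$, $L^{-1}=O(s)$ and, by \eqref{scales}, $\vs M^2=o(s)$.

\subsection{Generation}

\begin{lem}\label{gen}
Let $\a\in(\a_-,\a_*)$ and $c>0$. There is $C_1$ with the following property. If $v(\tau',\cdot)\le\a$ within distance $cR$ of $y$, then $v(\tau,y)\le\a+o(1)$ for $0\le\tau-\tau'\le C_1\log R+1$. During the last unit of this time, $v(\tau,y)\le\a_-+s/8$.
\end{lem}

\begin{proof}
Let $Y'=f(Y)+C\vs$ with $Y(\tau')=\a$. Then $Y\le\a$, and $Y\le\a_-+C\vs+R^{-1}$ after time $C_1\log R$. The difference $v-Y$ is a subsolution of a linear parabolic equation with bounded coefficients. On $\R^d$ it lies below $C\exp\{C(\tau-\tau')+\sqrt{1+|\cdot-y|^2}-cR\}$.
\end{proof}

Comparison with $Y'=f(Y)-C\vs$ gives $v\ge\a_--o(1)$ for $\tau\ge C\log R$. Together with the lemma, this proves part (1) of Theorem \ref{thmB}.

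\subsection{The correction on almost planar profiles}

Let $U_0$ be the increasing standing wave, so that $\fa(U_0)'=q_0(U_0)$ and $\fa(U_0)''=-f(U_0)$. Define $\mathfrak b^\e(U_0(z),n)$ as the value of $\cB^\e[U_0(z+n\cdot y)]$ at $y=0$. Put
$$\beta=n_0\cdot\bb/L,\qquad q_1(u)=-q_0(u)^{-1}\int_{\a_-}^u\beta q_0 .$$
The last integral vanishes at both $\a_\pm$, so $|q_1|\le Cq_0/L$ on $I$. For $d\ge3$, integrate $\cB^\e[U_0]$ against $\fa(U_0)'$. The fourth derivative in $\cB_0$ contributes zero, and two integrations by parts in the term $\Delta\cB_1$ give
\begin{equation}\label{speed}
\int a\,\mathfrak b^\e(u,n_0)\,du+L^2\int\beta q_1=\mathsf c(n_0)\int q_0+O(\e).
\end{equation}
The constant in $O(\e)$ does not depend on $\e$.

For small $\e_1>0$, let $I_1=[\a_-+\e_1,\a_+-\e_1]$ and
$$\fm(u)=1+\e_1^{-1}1(u\notin I_1)+\frac1{(s+q_0(u))\log(1/s)}.$$
For large $N$, $\int\fm$ is bounded independently of $\e$ and $\e_1$. Choose a smooth function $\mathfrak b(u,n)$, with compact support in $(\a_-,\a_+)$ in the variable $u$, which equals $\mathfrak b^\e$ on $I_1$ and satisfies $|\mathfrak b|\le|\mathfrak b^\e|$. Let $I_2\Subset(\a_-,\a_+)$ be an open interval containing $U_0([z-1,z+1])$ whenever $U_0(z)\in I_1$.

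If $\e_1$ is small in terms of $\e$, then \eqref{speed} holds with $\mathfrak b$ in place of $\mathfrak b^\e$. Moreover, for all unit vectors $n$,
\begin{equation}\label{rigid}
\begin{aligned}
\cB^\e[v](y)\le{}&\mathfrak b(v(y),n)+C_0\e\,\fm(v(y))\\
&+C1_{I_1}(v(y))\int_{|y'-y|<1}1_{I_2}(v)\,|a(v)\nabla v-q_0(v)n|^2dy'.
\end{aligned}
\end{equation}
If $v(y)\notin I_1$, this holds because $\cB^\e$ is bounded. If $v(y)\in I_1$, it follows by compactness. Indeed, $v$ is bounded in $C^3$, and $\cB^\e$ is continuous on $C^2$. By connectedness, a limit for which the integral vanishes is a planar wave on the unit ball.

\subsection{A convex weight}

Let $u_s=\a_-+s$. Put $q=s/M$ on $(-\infty,u_s]$. On the rest of $I$, define $q$ by
\begin{equation}\label{q}
qq'=-af-\beta(q_0+q_1)-3s^2a\fm+\upsilon q_0,
\end{equation}
where the constant $\upsilon$ is chosen so that $q(\a_+)=s$. Integrating \eqref{q},
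\begin{equation}\label{ups}
\Big|\upsilon\int q_0-\int\beta q_1\Big|\le Cs^2,\qquad\text{with $C$ independent of $\e$ and $\e_1$.}
\end{equation}
Consequently $q^2=(q_0+q_1)^2+O(s^2)$ for $u\ge u_s$. Near $\a_-$, for $u\ge u_s$, the right side of \eqref{q} is comparable to $u-\a_-$. Near $\a_+$, integration from $\a_+$ gives $q\asymp s+q_0$. Thus $q$ is positive. For $u\ge u_s$,
\begin{equation}\label{qb}
-C\le q'\le CM,\qquad q\ge\frac{c(s+q_0)}M,\qquad|q-q_0-q_1|\le\frac{Cs^2}{s+q_0}.
\end{equation}
Also, $\int_{u_s}^uq\le Cq(u)^2$ near $\a_-$, and $|\int_{\a_+}^uq|\le Cq(u)^2$ near $\a_+$.

Extend $a$ and $\bb$ by constants to the left of $I$. Fix a constant $\la$ so large that $\ga:=q'+\la a+\beta\ge1$ and $\ga+q'\ge1$. Define
$$z(u)=\int_{\a_-}^u\frac{a+\beta/\la}q,\qquad\Theta(u)=\int_{-\infty}^uqe^{\la z},\qquad\cT\phi(u)=\frac\la{\Theta'(u)}\int_{-\infty}^u\Theta'\phi .$$
Then $\Theta''=\ga e^{\la z}$ and $(q^2e^{\la z})'\ge\Theta'$. Hence $|\cT\phi|\le C\|\phi\|_\infty q$. By \eqref{qb},
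\begin{equation}\label{Th}
\frac{\Theta''}{\Theta'}\le\frac{CM^2}{s+q_0}\ \text{ for }u\ge\a_-,\qquad\Theta'\le\frac{CM^2}s\,\Theta .
\end{equation}
Since $(a+\beta/\la)\cT\phi=-(e^{-\la z})'\int_{-\infty}^u\Theta'\phi$, an integration by parts gives
\begin{equation}\label{T}
\int_{u_s}^{\a_+}a\,\cT\phi=\int q_0\phi+O(s\|\phi\|_\infty).
\end{equation}
Finally, put $z_j=z(\a_-+js/4)$. The gaps $z_2-z_1$ and $z_3-z_2$ are at least $cM$, and $z\le CM$ on $I$.

\subsection{Propagation}

Let $\sd$ be as in Theorem \ref{thmB}(2). We shall take $\e$ small in terms of $\e'$, and then $C_*$ large. Choose $\rho_0>0$ small enough that $\sd$ is smooth, $|\nabla\sd|=1$, and \eqref{strict} holds on $\{|\sd|\le2\rho_0\}$. Let $\tau_1=\lceil Rt_0/\vt+C_1\log R\rceil$. By Lemma \ref{gen}, after decreasing $\rho_0$, w.o.p.
\begin{equation}\label{bdry}
v\le\a_-+s/8\ \text{ on }\{\sd\le2\rho_0\},\ \text{ at time $\tau_1$, and afterwards within $2\rho_0$ of $\partial B$.}
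\end{equation}
The lemma also keeps $v$ below some $\a<\a_*$ on $\{\sd\le0\}$ up to time $\tau_1$. So it suffices to show that w.o.p.\ $v\le u_s$ on $\{\sd\le0\}$ for $\tau_1\le\tau\le Rt_1/\vt$.

Let $\bd$ be a smooth nondecreasing function of $R\,\sd(\vt\tau/R,y/R)$, with bounded derivatives. We take it equal to its argument on $[z_2+2,\rho_0R]$, equal to $z_2$ below $z_2-2$, and constant above $\rho_0R+2$. Let $\chi$ be a smooth cutoff in $B$, equal to $1$ at distance at least $\rho_0$ from $\partial B$. Put
$$\psi=\chi(y/R)e^{-\la\bd},\qquad\mathcal Y(\tau)=\int\psi\,\Theta(v)\,dy .$$

Call a point \emph{negligible} if $v\le\a_-+s/4$ or $\bd\ge\rho_0R$ there. At such points $e^{\la(z(v)-\bd)}\le e^{-cM}$. All other factors below are bounded by powers of $R$. So these points contribute $O(e^{-cM})$ to every integral. Under \eqref{bdry}, they include all points near $\{\chi\ne1\}$, and $\mathcal Y(\tau_1)\le1$.

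Suppose that \eqref{bdry} holds, and that $v\ge u_s$ at a point with $\bd\le z_2+2$. Then $v\ge\a_-+3s/4$ on a ball of radius $cs$. By \eqref{Th}, $\mathcal Y\ge R^{-C}e^{\la(z_3-z_2)}$. So there is $c_1>0$ such that
\begin{equation}\label{sup}
\mathcal Y\le e^{2c_1M}\quad\Longrightarrow\quad v<u_s\ \text{ on }\{\bd\le z_2+2\}.
\end{equation}
It remains to keep $\mathcal Y$ below this level. We compute its derivative while \eqref{bdry} holds and $\mathcal Y\le e^{2c_1M}$.

\emph{A corrector.} Put $\mathsf n=|\nabla\bd-n_0|$ and
$$k(u,\tau,y)=q\Delta\bd-\partial_\tau\bd\,\cT1+L^{-1}(\nabla\bd-n_0)\cdot\cT\bb+L^{-2}\mathfrak b(u,\nabla\bd).$$
Let $\bar k=\int_{u_s}^{\a_+}ak\big/\int_{u_s}^{\a_+}q$. Set $\mathsf r=\int_{u_s}^u(\bar kq-ak)$ for $u\ge u_s$, and $\mathsf r=0$ for $u\le u_s$. Put $\tilde{\mathsf r}=\partial_u\mathsf r+\la z'\mathsf r$. Where $\bd$ is not truncated, \eqref{T} gives
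\begin{equation}\label{kbar}
\bar k=\la_0\Delta\bd-\partial_\tau\bd+L^{-2}\frac{\int a\,\mathfrak b(u,n_0)\,du}{\int q_0}+O(\mathsf n\vt)+o(\vt).
\end{equation}
Since $\mathsf r$ vanishes at $u_s$ and at $\a_+$, we also have there
\begin{equation}\label{rb}
|\mathsf r|+q|\tilde{\mathsf r}|\le C\big(\mathsf nL^{-1}+O(\vt)\big)q^2,\qquad|\nabla_y\mathsf r|=o(\vt)q^2 .
\end{equation}
The constants multiplying $\mathsf n$ do not depend on $\sd$.

\emph{Completing the square.} Insert \eqref{forced} in $\mathcal Y'$. Integrate by parts in the term with $\Delta\fa(v)$, and in the part $(\bb/L-\beta\nabla\bd)\cdot\nabla v$ of the drift. Then add the identity
$$0=\int\dv\big\{\psi\,(q^2+\mathsf r)e^{\la z}\,\nabla\bd\big\}dy,$$
in which functions of $u$ are evaluated at $v$. The terms containing $\nabla v$ are
$$\psi e^{\la z}\big\{-a\ga|\nabla v|^2+(2q\ga+\tilde{\mathsf r})\nabla\bd\cdot\nabla v\big\}.$$
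Completing the square gives
\begin{equation}\label{Y}
\mathcal Y'=-\mathcal D+\int\psi\,\Theta'(v)\big\{\mathcal I+L^{-2}\cB^\e[v]+\xi\big\}dy+O(e^{-cM}),
\end{equation}
where
\begin{align*}
\mathcal D={}&\int\psi e^{\la z}a\ga\Big|\nabla v-\frac{2q\ga+\tilde{\mathsf r}}{2a\ga}\nabla\bd\Big|^2dy,\\
\mathcal I={}&f+|\nabla\bd|^2\Big\{\frac{qq'+\beta q+\partial_u\mathsf r}a+\frac{\beta\mathsf r}{aq}+\frac{\tilde{\mathsf r}^2}{4a\ga q}-\cT\beta\Big\}+\Big(q+\frac{\cT\beta}\la\Big)\Delta\bd\\
&-\partial_\tau\bd\,\cT1+L^{-1}\nabla\bd\cdot\cT\bb+q^{-1}\dv_y(\mathsf r\nabla\bd).
\end{align*}
The last divergence is taken at fixed $u$.

Consider a point that is not negligible. If $v\le u_s$, then $\mathcal I\le f(v)+Cs/M\le-cs$, while $s^2\fm=o(s)$ and $\mathfrak b=0$. If $v>u_s$, then $\bd$ is not truncated, by \eqref{sup}. In that case \eqref{q}, \eqref{qb} and \eqref{rb} give
$$\mathcal I+L^{-2}\mathfrak b\le-(3-o(1))s^2\fm+\frac qa\big\{\upsilon+\bar k+C\mathsf n\vt+o(\vt)\big\}.$$
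Here we used $\log(1/s)=o(L)$ to absorb $\beta(q-q_0-q_1)$. By \eqref{speed}, \eqref{ups} and \eqref{kbar}, the last bracket is at most
$$\vt\big\{(1-\theta)\la_0\Delta\sd-\partial_t\sd+\theta\mathsf c(n_0)+C'\e+C\mathsf n+o(1)\big\},$$
with $C'$ independent of $\e$. In $d=2$ this holds because $L^{-2}=o(\vt)$. Choose $\e<\e'/C'$, and then $C_*\ge C$. By \eqref{strict} the bracket is negative.

Next apply \eqref{rigid} with $n=\nabla\bd(y)$. On $\{v\in I_2\}$, the weight $\psi e^{\la z}$ varies by a bounded factor over unit distances, and $(2q\ga+\tilde{\mathsf r})/(2\ga)=q_0+o(1)$. So the last term of \eqref{rigid} contributes to \eqref{Y} at most
$$CL^{-2}\mathcal D+o(L^{-2})\int\psi\,\Theta'(v)\,dy.$$
Its first part is absorbed by $-\mathcal D$. As $C_0\e L^{-2}\le s^2$, we arrive at
\begin{equation}\label{Y2}
\mathcal Y'\le\int\psi\,\Theta'(v)\big\{\xi-\tfrac32s^2\fm(v)\big\}dy+Ce^{-cM}.
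\end{equation}

\emph{The random force.} The time interval has length at most $CR^2$. If $R<h^4$, then $|\xi|\le C\vs=o(s^2)$. In that case \eqref{Y2} gives $\mathcal Y\le2$ throughout, and we are done.

Let $R\ge h^4$, so that $M=h^2$. Stop at the first integer $n\ge\tau_1$ at which one of the following occurs:
\begin{itemize}
\item $\mathcal Y(n)>e^{c_1M}$;
\item the bound in Theorem \ref{thmA}(3) fails for this $n$;
\item during $[n,n+1]$, $u^n$ exceeds $\a_-+s/6$ somewhere on the set in \eqref{bdry}.
\end{itemize}
These events belong to $\cF_{n-1}$, and w.o.p.\ the last two never occur. Before stopping, \eqref{bdry} holds with $s/4$ in place of $s/8$, which is all we used. Also $\mathcal Y'\le\mathcal Y+1$, by \eqref{Th} and \eqref{Y2}. So $\mathcal Y\le e^{2c_1M}$, and \eqref{Y2} holds, on all of $[n,n+1]$.

Put $\xi^0=\xi-\E[\xi|\cF_{n-1}]$. At points that are not negligible, \eqref{Th} and \eqref{scales} give
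$$\Theta'(v)\xi\le\Theta'(u^n)\xi^0+\Theta'(v)\Big\{s^2+\frac{C\vs^2M^2}{s+q_0(v)}\Big\}\le\Theta'(u^n)\xi^0+\Theta'(v)s^2\fm(v).$$
The term $\Theta'(u^n)\xi^0$ has conditional mean zero. Hence, before stopping,
$$\E[\mathcal Y(n+1)|\cF_{n-1}]\le\mathcal Y(n)+Ce^{-cM}.$$
By the maximal inequality for nonnegative supermartingales, the stopped sequence exceeds $e^{c_1M}$ with probability at most $2e^{-c_1M}$, on the event $\mathcal Y(\tau_1)\le1$. In view of \eqref{sup}, the proof is complete. \qed

\section{Static estimates: Proofs of the results of Section \ref{s3}}\label{s6}

In the first two subsections, $H=H_{k+5}$, $D=D_{k+5}$, and all measures are restricted to $\La_{k+5}$.

\subsection{Proof of Theorem \ref{BG}}

By Lemma \ref{stein}, it suffices to bound $\sum_x(\mu^x-\mu)(F_x)$ for a centered local family $F_x$. Signs may be absorbed in $F_x$. The index $x$ ranges over a bounded shift of $\La_k$, and we put $F_x=0$ elsewhere. Replace $F_x(\eta)$ by $F_x(\eta\wedge2A)$, recentered. By \eqref{tail} this causes an error $N^Ce^{-cA}$. So we may assume $|F_x|\le CA$. We truncate $\om_x$ in the same way where it occurs in block averages.

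We use one consequence of the entropy inequality. Suppose $G_b\ge0$ depends only on the sites of $\La_{k+5}$ within distance $Cm$ of $b$. By superadditivity, for any $\ga>0$,
\begin{equation}\label{block}
\sum_bE_\mu G_b\le C\ga m^dH+\ga\sum_b\log E_\nu e^{G_b/\ga}.
\end{equation}
Let $|a_{b,x}|\le1(|b-x|\le m)$. Hoeffding's inequality for finitely dependent variables allows $\ga=CA^2m^d$ in \eqref{block}, and yields
\begin{equation}\label{hoef}
\sum_bE_\mu\Big(\sum_xa_{b,x}F_x\Big)^2\le CA^2m^d\big(|\La_k|+m^dH\big).
\end{equation}

Split $\mu^x-\mu$ according to \eqref{flow}. If $F_x$ does not depend on $\eta_y$, then $(\mu^y-\mu)(F_x)=E_\mu[\om_yF_x]$. Hence
$$\sum_{x,y}\mathsf q(y-x)(\mu^y-\mu)(F_x)=\sum_bE_\mu\big[(\mathsf u*F)_b(\mathsf u*\om)_b\big]+O(A^2r^{-d}|\La_k|).$$
By \eqref{hoef}, this is at most $CA^2(H+r^{-d}|\La_k|)$.

It remains to treat the flow. Fix $i$, and let $\Psi$ be $\Phi^r_i$ or its restriction to $\{|y|\ge m\}$. Put $S_b=\sum_x\Psi(b-x)F_x$. By \eqref{Hel},
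$$\Big|\sum_b(\mu^b-\mu^{b+e_i})(S_b)\Big|^2\le2D\sum_b(\mu^b+\mu^{b+e_i})(S_b^2).$$
We estimate $\sum_b\mu^b(S_b^2)$; the other sum is treated identically. Write $S_b=S_b'+S_b''$, where $S_b'$ contains the terms with $|b-x|\le A^4$.

Let $G_b=(1+\om_b)S_b'(\eta^{b,-})^21(\eta_b\le2A)$. It is bounded by $CA^{11}$, and $E_\nu G_b\le E_\nu(S_b')^2\le C\|\Psi\|_2^2$. Taking $\ga=CA^{11}$ in \eqref{block},
$$\sum_b\mu^b((S_b')^2)\le C\|\Psi\|_2^2|\La_k|+CA^{4d+11}H .$$
Note that $A^{4d+11}\le r^2$.

The function $S_b''$ does not depend on $\eta_b$, so $\mu^b((S_b'')^2)\le CAE_\mu(S_b'')^2$. Split it into dyadic shells $|b-x|\asymp2^j$. By \eqref{flow}, \eqref{hoef} and Minkowski's inequality,
$$\Big(\sum_bE_\mu(S_b'')^2\Big)^{1/2}\le CA\sum_{A^4\le2^j\le Cr}\big\{2^{j(1-d/2)}|\La_k|^{1/2}+2^jH^{1/2}\big\}.$$
Combining the two parts,
$$\sum_b\mu^b(S_b^2)\le C\big(\|\Psi\|_2^2+\fl/A\big)|\La_k|+CA^3r^2H .$$
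Always $\|\Psi\|_2^2\le C\fl$. For the restricted flow in $d\ge3$, $\|\Psi\|_2^2\le C/m$. Both assertions follow. \qed

\subsection{Proof of Proposition \ref{LSI}}

Summing along paths gives, for $|y|,|y'|\le C\ell$,
\begin{equation}\label{path}
\sum_{x\in\La_k}\He(\mu^{x+y},\mu^{x+y'})^2\le C|y-y'|^2D .
\end{equation}

\emph{Step 1: the density controls the jump rate.} We claim that
\begin{equation}\label{rate}
\sum_{x\in\La_k}E_\mu([\om]_x^\ell)^2\le C\ell^2D+Ch^2\de(\ell)^2|\La_k| .
\end{equation}
As in Lemma \ref{stein}, $w_y=\partial_y^*\kappa_y$ with $\kappa_y(j)=\nu_{u_y}(j)^{-1}\sum_{i>j}(i-u_y)\nu_{u_y}(i)$. This function is positive and at most $C(1+j)$. For large $j$ it is at least $(j+1-u_y)\fa_y/g(j+1)$. So (LG) gives $\kappa_y\ge c$.

Fix $x$, and write $p_y=\mathsf p_\ell(y-x)$ and $G=[\om]_x^\ell$. Then
$$[w]_x^\ell-G\sum_yp_y\kappa_y(\eta_y)=\sum_{y,y'}p_yp_{y'}\big\{(1+\om_y)\kappa_y(\eta_y-1)-(1+\om_{y'})\kappa_y(\eta_y)\big\}.$$
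Multiply by $G$ and take expectations. By (G2), $\sum_yp_y(1+\eta_y)^3\le C$. So, with an error $O(\ell^{-d})$, we may discard the terms $y=y'$ on the right, and replace $G$ there by the sum $G_{yy'}$ which omits $y$ and $y'$. The right side becomes
$$\sum_{y\ne y'}p_yp_{y'}(\mu^y-\mu^{y'})(\kappa_yG_{yy'}).$$
Put $\mathcal D_x=\sum p_yp_{y'}\He(\mu^y,\mu^{y'})^2$. By \eqref{Hel} and (G2), the last display is at most $C\mathcal D_x^{1/2}(E_\mu G^2+A^2\ell^{-2d})^{1/2}$ in absolute value. Using $\kappa_y\ge c$ and (G3), we get
$$E_\mu G^2\le C\big(\mathcal D_x+h^2\de(\ell)^2\big).$$
Summing over $x$ and using \eqref{path} proves \eqref{rate}.

\emph{Step 2: one site.} Let $F^2$ be a density with respect to $\nu_\rho$, where $F\ge0$. We claim that
\begin{equation}\label{one}
E_{\nu_\rho}[F^2\log F^2]\le C\sum_j(1+j)^2\nu_\rho(j)\{F(j+1)-F(j)\}^2 .
\end{equation}
Indeed, $F^2\log F^2-F^2+1\le C(F-1)^2\log(e+F)$. Since $F(j)^2\le1/\nu_\rho(j)$, (LG) gives $\log(e+F(j))\le C(1+j)^2$. Moreover, $|F(0)-1|\le\|F-F(0)\|_{L^2(\nu_\rho)}$. So the left side of \eqref{one} is at most $C\sum_j(1+j)^2\nu_\rho(j)\{F(j)-F(0)\}^2$. Now use \eqref{tail} and Young's convolution inequality.

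\emph{Step 3: the chain rule.} Order $\La_k$ lexicographically. Then $H_k=\sum_xH^x$, where $H^x$ is the mean relative entropy of $\eta_x$ given the earlier sites. Fix $x$, and let a bar denote the marginal on the sites of $\La_k$ up to and including $x$. By \eqref{one},
$$H^x\le C\sum_\xi(1+\xi_x)^2\big(\sqrt{\bar\mu^x(\xi)}-\sqrt{\bar\mu(\xi)}\big)^2 .$$
Put $m_\ell=\sum_y\mathsf p_\ell(y)\mu^{x+y}$. All sites $x+y$ in this sum come after $x$. Therefore $\bar m_\ell=(1+Y_\ell)\bar\mu$, where $Y_\ell$ is the conditional mean of $[\om]_x^\ell$ given the sites up to $x$. Inserting $\bar m_{\ell_0}$ and using (G1),
$$H^x\le CA^2\He(\mu^x,m_{\ell_0})^2+CE_\mu[(1+\eta_x)^2Y_{\ell_0}^2].$$
By (G2), $|Y_{\ell_0}|\le2A^{-2}$. So the last expectation is at most
$$Ch^2E_\mu Y_{\ell_0}^2+CA^{-2}\mu(\eta_x>h).$$
The entropy inequality gives $\mu(\eta_x>h)\le H^x+Ce^{-ch}$. The resulting term $CA^{-2}H^x$ is absorbed on the left. Finally,
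$$E_\mu Y_{\ell_0}^2\le C\He(\bar m_{\ell_0},\bar\mu)^2\le C\He(m_{\ell_0},m_\ell)^2+CE_\mu([\om]_x^\ell)^2 .$$
Sum over $x$, and use convexity, \eqref{path}, \eqref{rate} and $A\ell_0\le\ell$. \qed

\subsection{Proof of Lemma \ref{GK}}

Let $F$ be centered and local. The function $y\mapsto E_\nu[F\,\partial_y\sum_x\tau_xG]$ has finite support, and $\Phi$ is a unit flow from $0$. Summation by parts gives $\lan\mathbf j(F),\nabla G\ran=\llan\partial_0^*F,G\rran$. Hence
\begin{equation}\label{JV}
\lan\mathbf J(V),\nabla G\ran=\llan V,G\rran-\llan V,\eta_0\rran\,\llan\om_0,G\rran .
\end{equation}
Direct computation gives $\llan V^i,\eta_0\rran=0$ and $\llan G,L_{ZR}G\rran=-\fa\|\nabla G\|^2$. This proves (1).

If $\Xi\in\mathcal G$, take $\cL(V)=\lan\Xi,\mathbf J(V)\ran$. The required properties follow from \eqref{JV} when $\Xi=\nabla G$, and then by closure.

Conversely, assume \eqref{closed}. Let $F$ depend on $B(0,2\ell)$. By \eqref{flow}, since $d\ge3$,
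$$\|\mathbf j(F)\|^2\le C\|F\|^2\sum_{y-y'\in B(0,4\ell)}|\Phi(y)||\Phi(y')|\le C\ell^2\|F\|^2 .$$
If $\Xi'$ is local and centered, we may move the shifts onto $\Xi'$. As $\Phi$ is square summable, this gives $|\lan\Xi',\mathbf j(F)\ran|\le C(\Xi')\|F\|$. Approximating $\Xi$ by such $\Xi'$, we find $|\lan\Xi,\mathbf j(F)\ran|\le o(\ell)\|F\|$ as $\ell\to\infty$.

Let $B=B(0,\ell)$, and define a function on $\Z_+^B$ by $\Psi(\xi)=\cL(1(\eta_B=\xi))/\nu_B(\xi)$. Test \eqref{closed} with finitely supported functions of $\eta_B$. For sites and bonds in $B$, this gives
$$\|\partial_x\Psi\|=o(\ell),\qquad(\partial_{x+e_i}-\partial_x)\Psi=E_\nu[\tau_x\Xi_i|\eta_B].$$
Put $G=\Psi/|B|$. The $O(\ell^{d-1})$ bonds leaving $B$ contribute $o(1)$ to $\nabla G$. The bonds inside $B$ contribute $|B|^{-1}\sum_xE_\nu[\Xi_i|\eta_{B-x}]$, which tends to $\Xi_i$. So $\nabla G\to\Xi$. Finally, \eqref{tail} shows that $\partial_x[G(\eta\wedge j)]\to\partial_xG$ in $L^2$ as $j\to\infty$. Thus $\nabla G\in\mathcal G$, and (2) is proved.

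For (3), let $\rho_k\to\rho$, and let $\Xi^k=\fa^{-1}\Pi\mathbf J(V^j)$ at density $\rho_k$. The norms of the $\Xi^k$ are bounded. Along any free ultrafilter, their pairings with local functions of linear growth converge to those of some $\Xi\in L^2(\nu_\rho)^d$. The series defining $\mathbf j$ converge uniformly in $k$. Hence \eqref{closed}, with $\cL=\lan\Xi,\mathbf J(\cdot)\ran$, passes to the limit. So does the identity $\fa\lan\Xi,\nabla G\ran=\llan V^j,G\rran$. By (2), $\Xi=\fa^{-1}\Pi\mathbf J(V^j)$. Therefore $\Gamma_{ij}(\rho_k)=\lan\Xi^k,\mathbf J(V^i)\ran\to\Gamma_{ij}(\rho)$. \qed

\end{document}
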